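\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\T}{\mathcal T}
\newcommand{\tin}{\operatorname{in}}
\newcommand{\tout}{\operatorname{out}}
\newcommand{\child}{\operatorname{child}}
\newcommand{\loss}{\operatorname{loss}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\pas}{\mathrm{pas}}

\begin{document}

\title{Stronger Lower Bounds for the Directed Flow-Cut Gap and\\ One-Way Low-Diameter Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the multicommodity flow-cut gap of directed graphs on $n$ vertices is at least $n^{2/9-o(1)}$, for both multicut and sparsest cut. This improves the $\tilde\Omega(n^{1/7})$ bound of Chuzhoy and Khanna (STOC 2007, JACM 2009); the best known upper bound is $n^{1/3+o(1)}$. It follows that a directed low-diameter decomposition that bounds the distance of every pair that remains reachable, and not only of strongly connected pairs, must have loss $n^{2/9-o(1)}$. The bounds hold on sparse acyclic graphs with edge weights $0$ and $1$.
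\end{abstract}

\section{Introduction}

We study how well a directed graph can be decomposed into pieces of small diameter. Given a graph with non-negative edge weights $w$ and a parameter $\Delta$, a \emph{low-diameter decomposition} (LDD) with loss $\ell$ deletes a random set of edges that contains each edge $e$ with probability at most $\ell\cdot w(e)/\Delta$. In an undirected graph, loss $O(\log n)$ suffices to guarantee that any two vertices that remain connected were at distance at most $\Delta$~\cite{Bar96}.

This guarantee has two directed versions. The first asks it only of pairs that remain \emph{strongly} connected. Such decompositions drive the near-linear time algorithm for negative-weight shortest paths of Bernstein, Nanongkai and Wulff-Nilsen~\cite{BNW22}. Building on Seymour~\cite{Sey95}, Bringmann, Fischer, Haeupler and Latypov~\cite{BFHL25} obtained loss $O(\log n\log\log n)$, and Li, Mowry and Rao~\cite{LMR25} gave a faster algorithm with the same loss. So this version behaves almost like the undirected one. It says nothing, however, about a pair that is connected in one direction only, and on an acyclic graph it need not delete anything.

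The second version asks that $d(u,v)\le\Delta$ whenever $u$ can still reach $v$. We call it a \emph{one-way} LDD; it is also known as a Lipschitz quasipartition~\cite{MSS18}. This is the version needed to round the linear programs for multicut and sparsest cut, and its best possible loss is governed by the \emph{directed flow-cut gap}: the largest ratio between the cheapest way to separate a collection of source-sink pairs and the maximum multicommodity flow between them. See An and Filtser~\cite{AF26} for a recent discussion of directed decompositions and this gap.

In undirected graphs the gap is $\Theta(\log n)$~\cite{LR99,GVY96}. In directed graphs even its exponent is unknown. For multicut, the upper bound went from $\tilde O(\sqrt n)$~\cite{CKR05} to $O(\sqrt n)$~\cite{Gup03} to $\tilde O(n^{11/23})$~\cite{AAC07}, and recently to $n^{1/3+o(1)}$ in work of Bodwin and Samborska~\cite{BS26}.\footnote{The notation $\tilde O(\cdot)$ and $\tilde\Omega(\cdot)$ suppresses polylogarithmic factors in $n$.} On the other side, Saks, Samorodnitsky and Zosin~\cite{SSZ04} proved a nearly logarithmic lower bound, and Chuzhoy and Khanna~\cite{CK09} proved the first polynomial one, $\tilde\Omega(n^{1/7})$. To our knowledge, this bound has not been improved since it appeared in 2007.

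In this paper, we prove a lower bound of
\[ n^{2/9}\big/2^{O(\sqrt{\log n\log\log n})} \]
on the flow-cut gaps of directed multicut and directed sparsest cut, and on the loss of one-way LDDs. In particular, no rounding of the standard linear programs can guarantee a smaller factor over the fractional optimum. The proof is elementary and uses no outside results. We do not determine the exponent, which now lies between $2/9$ and $1/3$.

We next describe where the exponent $1/7$ comes from and how we improve it.

\subsection{Techniques}

The counts in this overview are informal and ignore lower-order factors. The goal is a gap of $L$ with as few vertices as possible. We want every source-sink path to use $L$ edges of weight $1$, called \emph{unit edges}, while every multicut contains a large fraction of all unit edges.

\paragraph{Tubes and counters.}
Give each pair a \emph{tube}: a grid with $2L$ time steps and $L$ counter values. In each time step a path may either do nothing or cross a unit edge and increment its counter, and it must end with counter value $L$. Separating the pair requires deleting about $L$ of the $L^2$ unit edges, so one tube has no gap. A gap appears when each unit edge is shared by $L$ tubes whose counters are aligned at random. Then a sparse set of unit edges is unlikely to block a given tube, and a union bound shows that no sparse set blocks them all. This use of randomness goes back to~\cite{CK09}.

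The difficulty is that a path can now change tubes and return to its own tube with a larger counter. The usual remedy is convexity, as in~\cite{Beh46,Hes03}. Each tube moves through a lattice with a velocity $v$, changing its \emph{position} by $v$ and its \emph{height} by $-v^2$ per step, and a path that mixes velocities cannot reach the right endpoint. With $L$ velocities we need $L$ times, $L^2$ positions, $L^3$ heights and $L$ counter values, for a total of $L^7$ vertices. This is one way to recover the bound of~\cite{CK09}, in the spirit of the reformulation through path systems by Bodwin, Hoppenworth and Trabelsi~\cite{BHT23}.

\paragraph{Overlapping tubes.}
In their lower bound for shortcut sets, Bodwin and Hoppenworth~\cite{BH23} showed that unique paths can be packed more tightly if paths with close velocities are allowed to overlap for a long time. This reduces the lattice to $L$ positions and $L^2$ heights. But overlapping tubes cannot have independent counters, since a path could jump from one counter to the other along the shared stretch.

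Our first step is to make the tubes recursive. Write $L=Q^k$. A tube of level $i$ is a grid with $2Q$ time steps and $Q$ counter values, in which the role of a unit edge is played by a tube of level $i-1$. Each level adds one digit to the velocity and one digit to the counter. Tubes that agree on their first $i$ velocity digits overlap by sharing whole tubes of level $i$, and each new counter digit receives its own random shift. The union bound then applies to one level at a time. This leads to $L^5$ vertices.

\paragraph{Storing the counter in the height.}
Our second step is to drop the requirement that paths be unique. We store the counter in the height, and only ask that using a wrong velocity loses more height than it can gain through the random shifts. With one position coordinate this saves nothing: adjacent velocities must differ by a loss of $L$, so the $L$ velocities need $L\cdot L^2$ heights.

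We therefore use two position coordinates, with velocities in a $\sqrt L\times\sqrt L$ grid. Now $L\cdot L$ heights suffice. The first coordinate carries the velocity digits of the lower half of the levels, and takes $L$ values. The second carries the digits of the upper half. It changes only once every $\sqrt L$ time steps, so it takes only $\sqrt L$ values. The total is
\[ \underbrace{L}_{\text{times}}\cdot\underbrace{L\cdot\sqrt L}_{\text{positions}}\cdot\underbrace{L^2}_{\text{heights}}=L^{9/2} .\]
The price is that some detours now lose very little height, so the shifts at the upper levels must not depend on the first coordinate. We show that the remaining randomness is still enough for the union bound.

\subsection{Preliminaries and Paper Structure}

All graphs are directed. We write $w(\Pi)$ for the weight of a path $\Pi$ and $d(u,v)$ for the distance from $u$ to $v$. An edge set $F$ \emph{separates} an ordered pair $(u,v)$ if $G-F$ has no path from $u$ to $v$. We write $[P]=\{1,\ldots,P\}$ and $e_3=(0,0,1)$. For a string $\sigma=\sigma_1\cdots\sigma_i$, we write $\sigma|j$ for its prefix of length $j$, and $\sigma^-$ for $\sigma|(i-1)$.

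Section~\ref{sec:graph} builds the graph and proves its properties. Section~\ref{sec:gap} defines the flow-cut gaps and derives the lower bounds. It uses only the statement of Theorem~\ref{thm:graph}, so it can be read first.

\section{The Hard Graph}\label{sec:graph}

This section proves the following theorem.

\begin{theorem}\label{thm:graph}
Let $h\ge1$ and $Q$ be positive integers, and set $k=2h$, $A=4Q$ and $N=A^{9h+6}$. Suppose that $Q\ge4\ln N$. There is an acyclic graph $G$ with at most $N$ vertices and edges and with edge weights in $\{0,1\}$, together with $Q^kA^{5h}$ source-sink pairs, such that:
\begin{enumerate}
\item The graph has at most $13(2Q)^kA^{7h+3}$ unit edges.
\item Every pair is at distance at least $Q^k$.
\item Every set $F$ of unit edges separates at most $\left(\frac{16\ln N}Q\right)^k|F|$ pairs.
\end{enumerate}
\end{theorem}

We prove the three properties in Sections~\ref{sec:construction}, \ref{sec:long} and~\ref{sec:robust}, respectively. The first two hold for every outcome of the random shifts. Throughout, $P=2Q$ and $\Sigma=\{0,\ldots,Q-1\}$.

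\subsection{The Main Construction}\label{sec:construction}

\paragraph{Directions.}
A \emph{direction} of level $i\in\{0,\ldots,k\}$ is a string $\sigma\in\Sigma^i$. Its \emph{velocity} $v(\sigma)=(v_1(\sigma),v_2(\sigma))$ is
\[ v_1(\sigma)=\sum_{1\le j\le\min\{i,h\}}\sigma_jA^{-j},\qquad v_2(\sigma)=\sum_{h<j\le i}\sigma_jA^{h-j} .\]
Both coordinates lie in $[0,1/4)$, and each determines the digits that appear in it. At a level $i\ge1$, we call coordinate $1$ \emph{active} if $i\le h$, and coordinate $2$ active if $i>h$. The other of the two is \emph{passive}. Thus the last digit of $\sigma$ affects only the active coordinate of $v(\sigma)$.

The \emph{height} of a point with respect to $\sigma$ is given by the linear function
\[ g_\sigma(x_1,x_2,y)=y+8A^k\,v_1(\sigma)\,x_1+8A^{k+h}\,v_2(\sigma)\,x_2 .\]
For $i\ge1$, define the \emph{move} $\mu(\sigma)$, the \emph{stride} $s(\sigma)$ and the \emph{span} $D(\sigma)$ by
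\[ \mu(\sigma)=\Big(A^i\,v_1(\sigma),\ A^{i-h}\,v_2(\sigma),\ -4A^{k+i}\,\|v(\sigma)\|^2\Big),\qquad s(\sigma)=D(\sigma^-)+2\mu(\sigma),\qquad D(\sigma)=P\cdot s(\sigma), \]
where $\|\cdot\|$ is the Euclidean norm and the empty direction has span $0$. The first two coordinates of a move are integers, and the second is $0$ when $i\le h$.

\paragraph{Tubes and windows.}
A \emph{tube} of level $i$ is a tuple $T=(\beta,\sigma,x_1,x_2,z)$, where $\beta\in[P]^{k-i}$ is its \emph{block}, $\sigma\in\Sigma^i$ is its direction, and $x_1,x_2,z$ are integers. Its \emph{start} is the unique point $p(T)=(x_1,x_2,y)\in\mathbb R^3$ with
\[ g_\sigma(p(T))=zA^i .\]
For $i\ge1$, we write $x_\act$ and $x_\pas$ for the active and passive coordinates among $x_1,x_2$. For each time $t\in[P]$, let
\[ \tilde p(T,t)=p(T)+(t-1)s(\sigma)+\mu(\sigma),\qquad \zeta(T,t)=\big\lfloor g_{\sigma^-}(\tilde p(T,t))/A^{i-1}\big\rfloor .\]
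Let $\tilde x_1,\tilde x_2$ be the first two coordinates of $\tilde p(T,t)$. The \emph{window} $W(T,t)$ consists of the level-$(i-1)$ tubes
\begin{equation}\label{eq:window}
\big(\beta t,\ \sigma^-,\ \tilde x_1,\ \tilde x_2,\ \zeta(T,t)+u\big),\qquad u=1,\ldots,2Q-1,
\end{equation}
where $\beta t$ is the string $\beta$ followed by $t$.

\begin{construction}\label{con:main}
The graph $G$ is built as follows.
\begin{enumerate}
\item Let $\T_k$ be the set of all level-$k$ tubes with $0\le x_1<A^k$, $0\le x_2<A^h$ and $0\le z<A^k$. For $i=k,\ldots,1$, let $\T_{i-1}$ be the union of the windows of the tubes in $\T_i$.
\item For each tuple $(\beta,\sigma,x_\act,z,t)$, sample an independent uniform \emph{shift} in $\{0,\ldots,Q-1\}$. For a tube $T$ of level $i\ge1$ and $t\in[P]$, let $r(T,t)$ be the shift of the corresponding tuple. For $j\in[Q]$, let $\child(T,t,j)$ be the tube~\eqref{eq:window} with $u=r(T,t)+j$.
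\item For each $T\in\T_0$, create a unit edge between two new vertices, from $\tin(T)$ to $\tout(T)$.
\item For each $T\in\T_i$ with $i\ge1$, create vertices $(T,t,j)$ for $0\le t\le P$ and $0\le j\le Q$. Set $\tin(T)=(T,0,0)$ and $\tout(T)=(T,P,Q)$. For each $t\in[P]$, add these edges of weight $0$:
 \begin{enumerate}
 \item a \emph{skip} edge from $(T,t-1,j)$ to $(T,t,j)$, for $0\le j\le Q$;
 \item an \emph{entry} edge from $(T,t-1,j-1)$ to $\tin(\child(T,t,j))$, for $j\in[Q]$;
 \item an \emph{exit} edge from $\tout(\child(T,t,j))$ to $(T,t,j)$, for $j\in[Q]$.
 \end{enumerate}
\item The source-sink pairs are $(\tin(T),\tout(T))$ for $T\in\T_k$.
\end{enumerate}
\end{construction}

\begin{remark}
The number of pairs is $|\T_k|=Q^kA^{5h}$. The sets $\T_i$ and the windows do not depend on the shifts. The graph is acyclic: label each vertex by its block and time, and recursively place everything in block $\beta t$ between the labels $(\beta,t-1)$ and $(\beta,t)$. Every edge goes forward in this order.
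\end{remark}

\begin{lemma}\label{lem:window}
Let $i\ge1$.
\begin{enumerate}
\item For each $T\in\T_i$ and $t\in[P]$, there is an \emph{offset} $o(T,t)\in(-1,Q-1]$ such that
\[ p(\child(T,t,j))=\tilde p(T,t)+\big(o(T,t)+j\big)A^{i-1}e_3\qquad\text{for all }j\in[Q] .\]
Tubes that agree in $(\beta,\sigma,x_\act,z)$ have the same offset at each time $t$.
\item Each tube of $\T_{i-1}$ lies in at most $Q$ of the windows $W(T,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $g_\sigma-g_{\sigma^-}$ depends only on the active coordinate. By linearity,
\[ g_{\sigma^-}(\tilde p(T,t))=zA^i+cA^{i-1},\qquad\text{and so}\qquad\zeta(T,t)=zA+\lfloor c\rfloor, \]
for a real number $c$ that depends only on $(\sigma,x_\act,t)$. The tube~\eqref{eq:window} therefore starts at
\begin{equation}\label{eq:start}
\tilde p(T,t)+(u+\lfloor c\rfloor-c)A^{i-1}e_3 .
\end{equation}
The first part follows with $o(T,t)=r(T,t)+\lfloor c\rfloor-c$.

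A tube in $W(T,t)$ determines $\beta$, $t$ and $\sigma^-$. Fix one of the $Q$ choices for the last digit of $\sigma$. This determines the coordinates $x_1,x_2$ of $T$, and hence $c$. A window covers fewer than $A$ consecutive values of the last entry in~\eqref{eq:window}, so at most one value of $z$ is possible.
\end{proof}

\begin{lemma}\label{lem:size}
We have $|\T_0|\le13P^kA^{7h+3}$. The graph has at most $N$ tubes, and at most $N$ vertices and edges.
\end{lemma}
\begin{proof}
Every tube is obtained from some $T\in\T_k$ by repeatedly passing to a member of a window. Let $\sigma$ be the direction of $T$. By~\eqref{eq:start}, the start of the resulting tube is $p(T)$, plus some of the moves that make up $D(\sigma)$, plus a multiple of $e_3$ between $0$ and $\sum_{i=1}^kA^i/2\le A^k$.

The span $D(\sigma)$ consists of $2P^{k-i+1}$ copies of $\mu(\sigma|i)$ for each $i\in[k]$. Since $P=A/2$, we have $\sum_i2P^{k-i+1}A^i\le2A^{k+1}$. Also,
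\[ \mu(\sigma|i)\in A^i\cdot\big([0,1/4]\times[0,A^{-h}/4]\times[-A^k/2,0]\big) .\]
So any partial sum of these moves lies in $[0,A^{k+1}/2]\times[0,A^{h+1}/2]\times[-A^{2k+1},0]$.

The third coordinate of $p(T)$ has absolute value at most $4A^{2k}$. Hence every tube starts at a point with
\[ 0\le x_1<A^{k+1},\qquad0\le x_2<A^{h+1},\qquad|y|\le2A^{2k+1} .\]
The height of such a point in any direction has absolute value at most $6A^{2k+1}$. So at level $i$ there are at most $13A^{2k+1-i}$ values of $z$, and
\[ |\T_i|\le P^{k-i}\cdot Q^i\cdot A^{k+1}\cdot A^{h+1}\cdot13A^{2k+1-i}=13P^kA^{7h+3}(2A)^{-i} .\]
Summing over $i$ gives at most $A^{9h+4}$ tubes. Each contributes at most $A^2$ vertices and edges.
\end{proof}

\subsection{All Source-Sink Paths Are Long}\label{sec:long}

Fix a \emph{reference direction} $\rho\in\Sigma^k$, and let $f=g_\rho$. We measure all progress by the linear function $f$. For a direction $\sigma$ of level $i\ge1$, define
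\[ \loss(\sigma)=f(\mu(\rho|i))-f(\mu(\sigma)) .\]
Let $H_i=A^h$ for $i\le h$, and $H_i=A^k$ for $i>h$.

\begin{lemma}\label{lem:loss}
Let $\sigma\ne\rho|i$ be a direction of level $i\ge1$. Then $\loss(\sigma)\ge2A^i$. If $v(\sigma)$ and $v(\rho|i)$ differ in the active coordinate, then $\loss(\sigma)\ge2H_i$.
\end{lemma}
\begin{proof}
Expanding the definitions gives $f(\mu(\sigma))=4A^{k+i}\big(\|v(\rho)\|^2-\|v(\sigma)-v(\rho)\|^2\big)$. Therefore
\[ \loss(\sigma)=4A^{k+i}\sum_{a=1}^2\Big[\big(v_a(\sigma)-v_a(\rho)\big)^2-\big(v_a(\rho|i)-v_a(\rho)\big)^2\Big] .\]
The bracket for $a$ vanishes if $v_a(\sigma)=v_a(\rho|i)$. Otherwise, let $b$ be the number of digits in $v_a(\sigma)$, namely $b=\min\{i,h\}$ for $a=1$ and $b=i-h$ for $a=2$. Both $v_a(\sigma)$ and $v_a(\rho|i)$ are multiples of $A^{-b}$, and $v_a(\rho)$ is within $A^{-b}/4$ of $v_a(\rho|i)$. So the bracket is at least $(\frac9{16}-\frac1{16})A^{-2b}$, and it contributes at least $2A^{k+i-2b}$ to the loss. This bound equals
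\begin{itemize}
\item $2A^{2h-i}\ge2A^h$ if $a=1$ and $i\le h$,
\item $2A^i$ if $a=1$ and $i>h$, and
\item $2A^{4h-i}\ge2A^k$ if $a=2$ and $i>h$.
\end{itemize}
The first and third cases are those in which $a$ is active.
\end{proof}

Let $G_i$ be the subgraph induced by the vertices of the tubes of level at most $i$. A \emph{traversal} of level $i$ is a path $\Pi$ in $G_i$ from $\tin(T)$ to $\tout(T')$, for some $T,T'\in\T_i$. The two tubes may differ. If $T'$ has direction $\sigma'$, define
\[ \disp(\Pi)=p(T')+D(\sigma')-p(T),\qquad\gain(\Pi)=f\big(\disp(\Pi)-D(\rho|i)\big)+A^i .\]
For $i\ge1$, we say that $\Pi$ \emph{drifts} if $\disp(\Pi)-D(\rho|i)$ is nonzero in the active coordinate of level $i$. The \emph{penalty} of level $i$ is
\[ \pi_i=2H_i-(A+A^2+\cdots+A^i)\ge0 .\]

The next lemma is the core of the proof. It says that gain must be paid for with unit edges, and that a drifting path pays an extra penalty.

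\begin{lemma}\label{lem:gain}
Every traversal $\Pi$ of level $i$ satisfies $\gain(\Pi)\le4^iw(\Pi)$. If $i\ge1$ and $\Pi$ drifts, then $\gain(\Pi)\le4^iw(\Pi)-\pi_i$.
\end{lemma}
\begin{proof}
We use induction on $i$. A traversal of level $0$ is a single unit edge, with $\disp(\Pi)=0$ and $\gain(\Pi)=1$. We will also use the following observation. Moves of level at most $h$ have second coordinate $0$, so a tube of such a level has the same $x_2$ as its children. Hence
\begin{equation}\label{eq:flat}
\text{all tubes visited by a traversal of level at most $h$ have the same coordinate $x_2$.}
\end{equation}

Let $i\ge1$. The vertices of $\Pi$ that belong to tubes of level $i$ are $(T_t,t,j_t)$ for $t=0,\ldots,P$, where all $T_t$ have the same block, $j_0=0$ and $j_P=Q$. We call the part of $\Pi$ between times $t-1$ and $t$ its \emph{step} $t$, and write $w_t$ for its weight. A step is either a skip edge, or an entry edge followed by a traversal of level $i-1$ and an exit edge.

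Let $q_t=p(T_t)+t\cdot s(\sigma^{(t)})$, where $\sigma^{(t)}$ is the direction of $T_t$. Define
\[ \delta_t=q_t-q_{t-1}-s(\rho|i),\qquad\gamma_t=f(\delta_t)+4(j_t-j_{t-1})A^{i-1} .\]
Then $\sum_t\delta_t=\disp(\Pi)-D(\rho|i)$. Since $4QA^{i-1}=A^i$, we also have $\sum_t\gamma_t=\gain(\Pi)$. Say that step $t$ \emph{drifts} if the active coordinate of $\delta_t$ is nonzero. If $\Pi$ drifts, then so does some step. It therefore suffices to prove that
\begin{equation}\label{eq:step}
\gamma_t\le4^iw_t\ \text{ for every step},\qquad\gamma_t\le4^iw_t-\pi_i\ \text{ for every drifting step.}
\end{equation}
Fix $t$. We use the symbols $T,\sigma,z,j$ for the tube $T_{t-1}$, its direction, its last entry and $j_{t-1}$, and the symbols $T',\sigma',z',j'$ for the corresponding objects at time $t$.

\paragraph{Skip edges.}
Here $T'=T$ and $j'=j$, so $\delta_t=s(\sigma)-s(\rho|i)$. The stride $s(\sigma)$ is a sum of moves of prefixes of $\sigma$, including two copies of $\mu(\sigma)$. All losses are non-negative by Lemma~\ref{lem:loss}, so $\gamma_t\le-2\loss(\sigma)\le0$. The active coordinate of $s(\sigma)$ is determined by the active coordinate of $v(\sigma)$. So if the step drifts, Lemma~\ref{lem:loss} gives $\gamma_t\le-4H_i\le-\pi_i$.

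\paragraph{Other steps.}
Now the step contains a traversal $\Pi_t$ of weight $w_t$ from $\tin(\child(T,t,j+1))$ to $\tout(\child(T',t,j'))$. Let $E=\gain(\Pi_t)$, so that $E\le4^{i-1}w_t$ by induction. Let $o=o(T,t)$ and $o'=o(T',t)$. By Lemma~\ref{lem:window},
\[ \disp(\Pi_t)=\big(q_t-\mu(\sigma')+(o'+j')A^{i-1}e_3\big)-\big(q_{t-1}+\mu(\sigma)+(o+j+1)A^{i-1}e_3\big) .\]
Using $s(\rho|i)=D(\rho|(i-1))+2\mu(\rho|i)$, we can rewrite this as
\begin{multline}\label{eq:delta}
\delta_t=\big[\disp(\Pi_t)-D(\rho|(i-1))\big]+\big[\mu(\sigma)-\mu(\rho|i)\big]+\big[\mu(\sigma')-\mu(\rho|i)\big]\\+(o-o'+j-j'+1)A^{i-1}e_3 .
\end{multline}
Applying $f$ gives
\begin{equation}\label{eq:fdelta}
f(\delta_t)=E-\loss(\sigma)-\loss(\sigma')+(o-o'+j-j')A^{i-1} .
\end{equation}
Since $|o-o'|<Q$ and $|j-j'|\le Q$, we obtain
\begin{equation}\label{eq:crude}
\gamma_t=E-\loss(\sigma)-\loss(\sigma')+\big(o-o'+3(j'-j)\big)A^{i-1}\le E-\loss(\sigma)-\loss(\sigma')+A^i .
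\end{equation}
There are three cases.

\textbf{Case 1:} The step drifts. Then one of the three brackets in~\eqref{eq:delta} is nonzero in the active coordinate of level $i$. If it is the second or the third, then one of the two losses is at least $2H_i$, and~\eqref{eq:crude} gives
\[ \gamma_t\le4^{i-1}w_t-2H_i+A^i\le4^iw_t-\pi_i .\]
Suppose it is the first. Then $i\ne1$, because this bracket is zero for a traversal of level $0$. Also $i\ne h+1$, because its second coordinate is then zero by~\eqref{eq:flat}. So levels $i-1$ and $i$ have the same active coordinate, $H_{i-1}=H_i$, and $\Pi_t$ drifts. By induction and~\eqref{eq:crude},
\[ \gamma_t\le4^{i-1}w_t-\pi_{i-1}+A^i\le4^iw_t-\pi_i .\]

\textbf{Case 2:} The step does not drift, and $\sigma\ne\rho|i$ or $\sigma'\ne\rho|i$. One of the two losses is at least $2A^i$, so~\eqref{eq:crude} gives $\gamma_t\le E\le4^iw_t$.

\textbf{Case 3:} The step does not drift, and $\sigma=\sigma'=\rho|i$. Then both losses vanish, $\delta_t=p(T')-p(T)$, and the tubes $T$ and $T'$ have the same $x_\act$. We claim that
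\[ f(\delta_t)=(z'-z)A^i .\]
Since $g_\sigma(\delta_t)=(z'-z)A^i$, it suffices to show that $f$ and $g_\sigma$ agree on $\delta_t$. If $i\le h$, this holds because the first two coordinates of $\delta_t$ are both zero, by~\eqref{eq:flat}. If $i>h$, then $v_1(\sigma)=v_1(\rho)$, so $f-g_\sigma$ depends only on the second coordinate, which is the active one. This proves the claim. We now compare $z$ with $z'$.
\begin{itemize}
\item If $z'=z$, then $o'=o$ by Lemma~\ref{lem:window}. So~\eqref{eq:fdelta} gives $E=(j'-j)A^{i-1}$, and $\gamma_t=4E$.
\item If $z'<z$, then $\gamma_t\le-A^i+4QA^{i-1}=0$.
\item If $z'>z$, then $f(\delta_t)\ge A^i$. By~\eqref{eq:fdelta}, $E\ge f(\delta_t)-2QA^{i-1}\ge f(\delta_t)/2$. Hence $\gamma_t\le f(\delta_t)+A^i\le2f(\delta_t)\le4E$.
\end{itemize}
In each of these cases $\gamma_t\le4^iw_t$, which completes the proof of~\eqref{eq:step}.
\end{proof}

\begin{lemma}\label{lem:distance}
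For every $T\in\T_k$, we have $d(\tin(T),\tout(T))\ge Q^k$.
\end{lemma}
\begin{proof}
Take the direction of $T$ as the reference direction $\rho$. Any path $\Pi$ from $\tin(T)$ to $\tout(T)$ is a traversal of level $k$ with $\disp(\Pi)=D(\rho)$, so $\gain(\Pi)=A^k$. Lemma~\ref{lem:gain} gives $w(\Pi)\ge A^k/4^k=Q^k$.
\end{proof}

\subsection{Small Cuts Separate Few Pairs}\label{sec:robust}

Let $Z\subseteq\T_{i-1}$. We say that $Z$ \emph{blocks} a tube $T\in\T_i$ if there are no times $t_1<\cdots<t_Q$ with $\child(T,t_j,j)\notin Z$ for all $j\in[Q]$. The empty set blocks no tube.

\begin{lemma}\label{lem:block}
With probability at least $1-2/N^2$ over the shifts, the following holds for every $i\in[k]$ and every $Z\subseteq\T_{i-1}$. The set $Z$ blocks at most $\frac{16\ln N}Q|Z|$ tubes.
\end{lemma}
\begin{proof}
Different tubes may share their shifts, so we first split each level into independent classes. Define the \emph{class} of $T\in\T_i$ as $(\beta,\sigma^-,x_\pas)$. Two distinct tubes of one class differ in $(\sigma,x_\act,z)$, so their shifts are independent.

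Windows of tubes from different classes are disjoint. Indeed, a member of $W(T,t)$ determines $\beta$, $t$ and $\sigma^-$. In the passive coordinate of level $i$, it differs from $T$ by an amount that depends only on $\sigma^-$ and $t$, because the last digit of $\sigma$ does not affect that coordinate of $\mu(\sigma)$ or $s(\sigma)$. So it also determines $x_\pas$. Thus the classes partition $\T_{i-1}$ as well as $\T_i$, and it suffices to prove the bound for nonempty sets $Z$ that lie in the windows of a single class.

Fix such a set $Z$, and let $b=|Z|$. Call a tube $T$ of the class \emph{heavy} if $\sum_t|Z\cap W(T,t)|>Q^2/4$, and \emph{light} otherwise. This does not depend on the shifts. By Lemma~\ref{lem:window}, there are at most $Qb/(Q^2/4)=4b/Q$ heavy tubes.

Consider a light tube $T$, and scan the times $t=1,\ldots,P$ in order. Suppose there have been $j<Q$ successes before time $t$. Declare a success if $\child(T,t,j+1)\notin Z$, and a failure otherwise. Stop after $Q$ successes. Given the earlier shifts, $\child(T,t,j+1)$ is uniform over $Q$ distinct members of $W(T,t)$. So the conditional probability of a failure at time $t$ is at most $\theta_t=|Z\cap W(T,t)|/Q$, and $\sum_t\theta_t\le Q/4$. The number $X$ of failures therefore satisfies
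\[ \mathbb E[e^X]\le\prod_t\big(1+(e-1)\theta_t\big)\le e^{(e-1)Q/4}\le e^{Q/2} .\]
If $T$ is blocked, there are fewer than $Q$ successes among the $P=2Q$ times, so $X>Q$. By Markov's inequality, $T$ is blocked with probability at most $e^{-Q/2}$.

Let $u=\lfloor12b\ln N/Q\rfloor+1$. Using independence within the class and $Q\ge4\ln N$, the probability that $Z$ blocks at least $u$ light tubes is at most
\[ N^ue^{-Qu/2}\le e^{-Qu/4}\le N^{-3b} .\]
Over all levels and classes, there are at most $N^b$ sets $Z$ of size $b$. So the probability that this happens for any $Z$ is at most $\sum_{b\ge1}N^{-2b}\le2/N^2$. Otherwise, every $Z$ blocks at most $(4+12\ln N)\,b/Q\le16b\ln N/Q$ tubes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Use Construction~\ref{con:main} with shifts that satisfy Lemma~\ref{lem:block}. The size bounds and the first property are Lemma~\ref{lem:size}, and the second property is Lemma~\ref{lem:distance}.

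For the third, let $F$ be a set of unit edges. Let $Z_0\subseteq\T_0$ be the tubes whose edge is in $F$, and let $Z_i\subseteq\T_i$ be the tubes blocked by $Z_{i-1}$. We show by induction that $G-F$ has a path from $\tin(T)$ to $\tout(T)$ for every $T\in\T_i\setminus Z_i$. This is clear for $i=0$. For $i\ge1$, take times $t_1<\cdots<t_Q$ that witness that $T$ is not blocked. At time $t_j$, pass through $\child(T,t_j,j)$ using the induction hypothesis, and at all other times use a skip edge.

So $F$ separates at most $|Z_k|$ pairs, and Lemma~\ref{lem:block} gives $|Z_k|\le(16\ln N/Q)^k|F|$.
\end{proof}

\section{Flow-Cut Gaps and One-Way Decompositions}\label{sec:gap}

We now derive our main theorem.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$, there is an acyclic graph with at most $n$ vertices and edges for which each of the following is at least $n^{2/9}/2^{O(\sqrt{\log n\log\log n})}$:
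\begin{enumerate}
\item the multicut gap, for suitable source-sink pairs and integer capacities in $[1,n]$;
\item the sparsest cut gap, for the same pairs and capacities and with unit demands;
\item the loss of every one-way LDD, for suitable edge weights in $\{0,1\}$ and a suitable $\Delta$.
\end{enumerate}
\end{theorem}

\subsection{Additional Preliminaries}

Consider a graph with edge capacities and source-sink pairs. A \emph{multicommodity flow} sends flow along paths from each source to its own sink, subject to the capacities. A \emph{multicut} is an edge set that separates every pair. The \emph{multicut gap} is the minimum capacity of a multicut divided by the maximum total value of a multicommodity flow.

The \emph{sparsity} of an edge set is its capacity divided by the number of pairs that it separates. The \emph{maximum concurrent flow} is the largest $\lambda$ such that some multicommodity flow sends $\lambda$ units for every pair. The \emph{sparsest cut gap} is the minimum sparsity divided by the maximum concurrent flow. By linear programming duality, these two gaps are the integrality gaps of the standard relaxations.

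A \emph{one-way LDD} with parameter $\Delta$ and loss $\ell$ is a random edge set $F$ that always separates every ordered pair $(u,v)$ with $d(u,v)>\Delta$, and that contains each edge $e$ with probability at most $\ell\cdot w(e)/\Delta$.

\subsection{Analysis}

We first express all three bounds in terms of the parameters of Theorem~\ref{thm:graph}, and then choose the parameters.

\begin{lemma}\label{lem:ratio}
In the setting of Theorem~\ref{thm:graph}, let $\kappa=16\ln N$ and
\[ \Gamma=\frac{A^k}{13A^3(32\kappa)^k} .\]
There are integer capacities in $[1,N]$ for which the multicut gap and the sparsest cut gap of $G$ are at least $\Gamma$. Every one-way LDD of $G$ with $\Delta=Q^k/2$ has loss at least $\Gamma/2$.
\end{lemma}
\begin{proof}
Let $R=Q^kA^{5h}$ be the number of pairs and $M$ the number of unit edges. Give each unit edge capacity $1$, and give every other edge capacity $RQ^k\le N$.

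We claim that every edge set $F$ that separates at least one pair has sparsity at least $(Q/\kappa)^k$. If $F$ contains only unit edges, this is the third property of Theorem~\ref{thm:graph}. Otherwise its capacity is at least $RQ^k$, and it separates at most $R$ pairs. In particular, every multicut has capacity at least $R(Q/\kappa)^k$.

Every flow path uses at least $Q^k$ unit edges. So every multicommodity flow has total value at most $M/Q^k$, and the maximum concurrent flow is at most $M/(RQ^k)$. Both gaps are therefore at least
\[ \frac{R\,(Q/\kappa)^k\,Q^k}M\ \ge\ \frac{Q^{3k}A^{5h}}{13\,\kappa^k(2Q)^kA^{7h+3}}\ =\ \frac{Q^{2k}}{13\,(2\kappa)^kA^{k+3}}\ =\ \Gamma .\]

Finally, consider a one-way LDD $F$ with parameter $\Delta=Q^k/2$ and loss $\ell$. It separates all $R$ pairs, and with probability $1$ it contains no edge of weight $0$. Hence
\[ R(Q/\kappa)^k\le\mathbb E[|F|]\le2\ell M/Q^k ,\]
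and the same calculation gives $\ell\ge\Gamma/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda=\sqrt{\log n\log\log n}$, and set
\[ h=\lceil\log n/\Lambda\rceil,\qquad Q=\big\lfloor n^{1/(9h+6)}/4\big\rfloor .\]
Then $N\le n$ and $\log A=\Theta(\Lambda)$. For large $n$, we have $Q\ge4\ln N$ and $A\ge n^{1/(9h+6)}/2$. So Theorem~\ref{thm:graph} applies, and
\[ A^k\ge2^{-k}\,n^{2h/(9h+6)}=2^{-k}\,n^{2/9}\,n^{-4/(27h+18)}\ge n^{2/9}/2^{O(\Lambda)} .\]
Moreover $A^3=2^{O(\Lambda)}$ and $(32\kappa)^k=2^{O(h\log\log n)}=2^{O(\Lambda)}$. Thus $\Gamma\ge n^{2/9}/2^{O(\Lambda)}$, and Lemma~\ref{lem:ratio} finishes the proof.
\end{proof}

\begin{remark}
The same bound holds for two common variants. First, sparsest cut is sometimes restricted to the edges leaving a vertex set $U$, counting only pairs whose source is in $U$ and whose sink is not. This can only increase the minimum sparsity. Second, capacities may be placed on vertices. In that case, give capacity $1$ to $\tin(T)$ for $T\in\T_0$, and capacity $RQ^k$ to all other vertices. The only edge leaving such a vertex $\tin(T)$ is its unit edge, so the proof of Lemma~\ref{lem:ratio} is unchanged.
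\end{remark}

\end{document}
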